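\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\di}{\m​athsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Courant's nodal domain problem on RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
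We determine the optimal form of Courant's nodal domain theorem under a lower Ricci curvature bound. On every compact $\RCD(K,N)$ space, an eigenfunction for the $k$-th eigenvalue, $k\geq2$, has at most $2k-2$ nodal domains. For all $k\geq 2$, $n\geq6$ and $K<0$, this number is attained on a non-collapsed limit of closed $n$-manifolds with $\Ric\geq K$. Thus for each $k\geq3$ Courant's theorem is false on $\RCD$ spaces, and even on non-collapsed Ricci limit spaces.
\end{abstract}

\maketitle

\section{introduction}

The subject of this note is the number of nodal domains of solutions of
\begin{align}
\Delta u+\lambda u=0\label{eig}
\end{align}
on a compact $\RCD(K,N)$ space $(X,d,\meas)$. Throughout, $N<\infty$, $\meas$ has full support and $X$ is not a point. The equation is understood weakly.

\begin{Def}
A non-zero $u\in W^{1,2}(X)$ is an eigenfunction with eigenvalue $\lambda$ if
\begin{align}
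\int_X\la\na u,\na\phi\ra\,d\meas=\lambda\int_Xu\phi\,d\meas\quad\text{for all }\phi\in W^{1,2}(X).\label{weak}
\end{align}
\end{Def}

Eigenfunctions are Lipschitz, and the eigenvalues, repeated according to multiplicity, form a sequence $0=\lambda_1<\lambda_2\leq\dots\to\infty$, see \cite{AHPT}. We use the following terms.
\begin{itemize}
\item A nodal domain of $u$ is a connected component of $\{u\neq0\}$.
\item Courant's theorem holds on $X$ if, for each $k$, every eigenfunction with eigenvalue $\lambda_k$ has at most $k$ nodal domains.
\item $X$ is a non-collapsed Ricci limit space if it is a Gromov--Hausdorff limit of closed $n$-manifolds with $\Ric\geq K$ and volumes bounded away from zero, and $\meas=\mathcal H^n$. Such a space is $\RCD(K,n)$, see \cite{CC,GMS}.
\end{itemize}

Courant's theorem \cite{Co} holds on closed smooth manifolds. Its proof uses weak unique continuation, so it extends to compact $\RCD(K,2)$ spaces by the work of Deng and Zhao \cite{DZ1,DZ2}. De Ponti, Farinelli and Violo \cite{DFV} state its validity on $\RCD$ spaces as an open problem, and note that it is unknown for non-collapsed Ricci limit spaces as well. They prove a Pleijel theorem, which shows that on a non-collapsed space the bound can fail for at most finitely many $k$. For an individual $k$, the variational principle gives the bound $k+\mu-1$, where $\mu$ is the multiplicity of $\lambda_k$, see \cite{KS}.

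We begin in Section 2 with a bound that does not involve the multiplicity:

\begin{Thm}\label{upper}
On a compact $\RCD(K,N)$ space, every eigenfunction with eigenvalue $\lambda_k$, $k\geq2$, has at most $2k-2$ nodal domains.
\end{Thm}

In particular Courant's bound is correct for $k=2$. The number $2k-2$ comes from Alessandrini \cite{A}, who obtained it for elliptic operators with H\"older coefficients in Euclidean domains. In that setting solutions are $C^1$. A lower Ricci bound gives no modulus of continuity for the gradient \cite{DN}, and we use the Sobolev regularity of $|\na u|$ in its place.

Our main result, proved in Sections 3 to 5, is that this bound cannot be lowered:

\begin{Thm}\label{main}
Let $k\geq2$, $n\geq6$ and $K<0$. There is a compact non-collapsed limit of closed $n$-manifolds with $\Ric\geq K$ on which some eigenfunction with eigenvalue $\lambda_k$ has exactly $2k-2$ nodal domains.
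\end{Thm}

For $k\geq3$ this answers the problem in the negative. For instance, a third eigenfunction can have four nodal domains.

Our construction resembles the mechanism by which Deng and Zhao \cite{DZ1,DZ2} disprove strong unique continuation on the metric horn of \cite{CC}. A mode which oscillates along the link has a frequency that blows up at the tip, so it decays faster than any power, while a weight of power type maintains the curvature bound. A tip does not separate the space, whereas our modes decay towards a hypersurface. There the link cannot shrink. Instead we double the frequency of the mode infinitely often, in slabs of summable thickness. The large negative curvature caused by each doubling is confined to thin tubes of codimension two, and is compensated by a warping of power type around them. The result is a \emph{wall}, beyond which a given mode vanishes identically. We put walls in the necks of a cyclic chain of $k-1$ beads. Each bead then carries its own eigenfunction, and we show that these occur as low in the spectrum as Theorem \ref{upper} allows.

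Raising the frequency in infinitely many steps is an idea of Pli\'s \cite{P} and Miller \cite{M}. The local solutions with complex phase in Section 4, and the convexity condition behind them, go back to H\"ormander \cite{H}. For the calculus on $\RCD$ spaces we refer to \cite{G,S}, and for further discussion of unique continuation in this setting to \cite{HL,V}.

\section{nodal domain estimate on $\RCD(K,N)$ spaces}

This section is devoted to Theorem \ref{upper}. Besides the Lipschitz continuity of eigenfunctions, we need one consequence of the curvature bound.

\begin{Thm}(\cite{S,G})\label{reg}
If $u$ is a Lipschitz function on a compact $\RCD(K,N)$ space with $\Delta u\in W^{1,2}(X)$, then $\Hess u\in L^2$, $|\na u|^2\in W^{1,2}(X)$ and $|\na|\na u|^2|\leq2|\Hess u||\na u|$.
\end{Thm}

Approximating by $(\delta+|\na u|^2)^{1/2}$, we see that $|\na u|\in W^{1,2}(X)$ for every eigenfunction.

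Let $u$ have eigenvalue $\lambda=\lambda_k>0$. Since $X$ is geodesic, each nodal domain $\Omega_i$ is open and $u_i=u1_{\Omega_i}$ is Lipschitz. By locality, $\na u_i=1_{\Omega_i}\na u$ a.e., and $\na u=0$ a.e.\ on $\{u=0\}$. Testing \eqref{weak} with $u_i$ shows that
\begin{align}
\int_X|\na v|^2d\meas=\lambda\int_Xv^2d\meas\quad\text{for all }v\in\operatorname{span}\{u_i\}.\label{null}
\end{align}
By the min-max principle the number $m$ of nodal domains is finite. Put
\[
\mathcal A=\Big\{c\in\R^m:\ \sum c_iu_i\text{ solves \eqref{eig}}\Big\}.
\]
A function satisfying \eqref{null} and orthogonal to the first $k-1$ eigenfunctions solves \eqref{eig}. Hence
\begin{align}
\dim\mathcal A\geq m-k+1.\label{dim}
\end{align}

\begin{Lem}\label{split}
Let $c\in\mathcal A$, $a\in\R$, and let $E$ be the union of the $\Omega_i$ with $c_i=a$. Then $u1_E$ solves \eqref{eig}.
\end{Lem}

\begin{proof}
As $(1,\dots,1)\in\mathcal A$, we may assume $a=0$. Let $v=\sum c_iu_i$, and take $c_0>0$ with $c_0\leq|c_i|$ whenever $c_i\neq0$. Then
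\[
G:=1_E|\na u|=\big(|\na u|-c_0^{-1}|\na v|\big)_+\in W^{1,2}(X).
\]
Let $\phi$ be Lipschitz and $\eta_\delta=\min(1,G/\delta)$. On $\{0<G<\delta\}$ we have $|\na u|<\delta$, so
\[
\int_X|\la\na u,\na\eta_\delta\ra|\,d\meas\leq\int_{\{0<G<\delta\}}|\na G|\,d\meas\to0\quad\text{as }\delta\to0.
\]
Testing \eqref{weak} with $\eta_\delta\phi$ and passing to the limit gives
\begin{align}
\int_E\la\na u,\na\phi\ra\,d\meas=\lambda\int_{E\cap\{|\na u|>0\}}u\phi\,d\meas.\label{lim}
\end{align}
In the case $c=0$, comparing \eqref{lim} with \eqref{weak} shows that $u=0$ a.e.\ on $\{|\na u|=0\}$. So for any $c$ the right side of \eqref{lim} equals $\lambda\int_Eu\phi\,d\meas$. Lipschitz functions are dense in $W^{1,2}(X)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Call $i$ and $i'$ equivalent if $c_i=c_{i'}$ for all $c\in\mathcal A$. There are at least $\dim\mathcal A$ classes. A generic $c\in\mathcal A$ takes different values on different classes, so by Lemma \ref{split} the sum of the $u_i$ over any one class is an eigenfunction. It has mean zero, hence each class has at least two elements. By \eqref{dim}, $m\geq2(m-k+1)$, that is, $m\leq2k-2$.
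\end{proof}

\begin{Rem}
If $m>k$ there are at least two classes, and $u$ is a sum of eigenfunctions living on disjoint open sets. Any counterexample to Courant's theorem must therefore be built from such pieces.
\end{Rem}

\section{Curvature and convexity estimates on a warped slab}

Here we construct the background metric for one doubling of the frequency, together with a function $h$ that will prescribe the size of the solution.

Fix $n\geq6$. Let $\T=\R/\Z$, and let $Z=\R\times\T^2\times\T^2$ have coordinates $z=(t,x,y)$. Let $\Theta$ be a flat torus of dimension $n-5$, and $g_E$ the flat product metric on $Z\times\Theta$. No estimate will depend on $\Theta$. For a large integer $j$ put
\[
\ep=j^{-2},\qquad \ell=\ep^{16},\qquad w=\ep^{40}.
\]
Constants are independent of $j$, and $o(1)$ refers to $j\to\infty$, uniformly in $z$. We call a quantity \emph{tame} if it is bounded, uniformly in $z$, by a fixed power of $j$. The symbol $\p$ denotes coordinate derivatives.

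Fix $H\in C^\infty([-4,4])$ with $H'>0$ such that
\[
H(s)=\tfrac s2+\tfrac74+\tfrac{s^2}{1000}\ \text{ on }[1,4],\qquad H(s)=3s+\tfrac72+\tfrac{s^2}{1000}\ \text{ on }[-4,-1].
\]
Taking $H$ close to affine on $[-1,1]$, we have
\begin{align}
H(s)-\min(s,2s)\ \begin{cases}\geq\frac14,&|s|\leq3,\\ \leq-\frac1{10},&3.8\leq|s|\leq4.\end{cases}\label{H}
\end{align}
Fix $A>0$ with $H''+\min(A,AH'/2)\geq1$ on $[-1,1]$.

We use three fixed smooth cutoffs with values in $[0,1]$. The function $\chi$ equals $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. The function $\eta_1\in C_c^\infty(-\frac32,\frac32)$ equals $1$ near $[-1,1]$, and $\eta_2\in C_c^\infty(-2,2)$ equals $1$ on $[-\frac32,\frac32]$. Let $\varrho$ be the distance from $y$ to $\ell\Z^2$ and $R=(\varrho^2+w^2)^{1/2}$. Define
\begin{align*}
V&=\exp\Big(\frac{Aw}\ep\,\eta_1(t/\ep)\chi(\varrho/w)\,Q(t/w)\Big),\qquad Q(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\ \sin\theta&-\cos\theta\end{pmatrix},\\
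\beta&=-\Lambda\ep^{29}\,\eta_2(t/\ep)^2\,\chi(8\varrho/\ell)\,R^{1/4},
\end{align*}
and
\begin{align}
\bar g=dt^2+V(dx,dx)+e^{2M\beta}|dy|^2,\qquad g_1=e^{2\beta}(\bar g+g_\Theta).\label{g1}
\end{align}
The constants $M$ and $\Lambda$ are chosen below. Note that $\det V=1$.

Let $q$ be the $\ell$-periodic function of mean zero for which $q''$ is the mollification at scale $w$ of $1-\ell\sum_{i\in\Z}\delta_{i\ell}$. Then $q''=1$ at distance at least $w$ from $\ell\Z$, and $|q|\leq C\ell^2$, $|q'|\leq C\ell$, $|q''|\leq C\ell/w$. On $\{|t|\leq4\ep\}$ set
\begin{align}
h=\ep H(t/\ep)+\frac A\ep\,\eta_1(t/\ep)\big(q(y_1)+q(y_2)\big).
\end{align}
The derivatives of $V,\beta,h$ of any fixed order are tame.

\begin{Pro}\label{back}
There are $M,\Lambda$ such that the following hold for large $j$.
\begin{itemize}
\item[(1)] $g_1=g_E$ for $|t|\geq2\ep$, $|g_1-g_E|=O(\ep^{33})$, and $\Ric_{g_1}\geq-o(1)g_1$.
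\item[(2)] At each point of $Z$ with $|t|\leq4\ep$, the gradient $p=\na h$ equals $H'(t/\ep)\p_t+o(1)$, and there is a vector $\xi\perp p$ with $|\xi|=|p|$ and
\begin{align}
\Hess h(p,p)+\Hess h(\xi,\xi)\geq2|p|^2.\label{convex}
\end{align}
Here all operations refer to $\bar g$.
\end{itemize}
\end{Pro}

\begin{proof}
(1) We have $|\beta|=O(\ep^{33})$ and
\[
|V-I|\leq Cw/\ep,\qquad|\p V|\leq C/\ep,\qquad|\p^2V|\leq C/(\ep w).
\]
This gives the first two assertions. Expanding the Ricci tensor at $g_E$, we find
\begin{align}
\Ric_{g_1}={}&-(n-2)\p_y^2\beta-(\Delta_y\beta)(g_E+M|dy|^2)\label{ric}\\
&+O\big(|\p_t\p\beta|+|\p\beta|^2+|\p^2V|+|\p V|^2\big)+o(1)|\p^2\beta|.\notag
\end{align}
The constant in $O$ depends only on $n$ and $M$. Where $\varrho\geq\ell/4$ we have $V=I$, and all terms are $O(\ep^{29}\ell^{-7/4})=O(\ep)$.

Where $\varrho\leq\ell/4$, put $\Pi=\Lambda\ep^{29}\eta_2^2R^{-7/4}$. In two dimensions $\Delta_yR^{1/4}\geq\frac1{16}R^{-7/4}$. Thus $-\Delta_y\beta\geq\Pi/16$, while $|\p_y^2\beta|\leq C\Pi$ with $C$ absolute. The tensor $\p_y^2\beta$ has only $y$-components. So for $M=M(n)$ large, the first line of \eqref{ric} is at least $\frac\Pi{16}g_E$. Moreover
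\[
|\p_t\p_y\beta|\leq C\ep^{-1}(\Lambda\ep^{29}R^{1/4})^{1/2}\,\Pi^{1/2}=o(1)\Pi^{1/2},\qquad|\p_y\beta|^2=o(1)\Pi,
\]
and $|\p_t\beta|+|\p_t^2\beta|=o(1)$. Hence the errors involving $\beta$ are $o(1)(\Pi+1)$. On the support of $V-I$ we have $\eta_2=1$ and $R\leq4w$, so $\Pi\geq4^{-7/4}\Lambda/(\ep w)$. For $\Lambda$ large, the errors involving $V$ are therefore at most $\Pi/32$. This proves (1).

(2) From the definition of $h$,
\begin{gather*}
h_t=H'+o(1),\qquad h_{tt}=H''/\ep+o(1),\qquad\p_yh_t=o(1),\\
|\p_yh|=O(\ep^{15}),\qquad|\p_y^2h|=O(\ep^{-25}).
\end{gather*}
Also $|\p_y\beta|=O(1/\ep)$ and $\p_t\beta=o(1)$. So on vectors without $x$-component, $\Hess h=\p^2h+o(1)$. Since $|\p_y^2h||\p_yh|^2=O(\ep^5)$, we get
\[
\Hess h(p,p)=(H''+o(1))|p|^2/\ep.
\]
A vector $\xi$ tangent to the $x$-torus is orthogonal to $p$, and $\Hess h(\xi,\xi)=\frac12(\p_pV)(\xi,\xi)$. This form has trace zero with respect to $V$, because $\det V=1$. There are three cases.

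If $|t|\geq\ep$, then $H''=1/500$. We take $\xi$ tangent to the $x$-torus with $\Hess h(\xi,\xi)\geq0$.

If $|t|<\ep$ and some $y_i$ has distance at least $w$ from $\ell\Z$, we take $\xi$ parallel to $h_t\p_{y_i}-h_{y_i}\p_t$. Then $\Hess h(\xi,\xi)=(A+o(1))|\xi|^2/\ep$.

Otherwise $|t|<\ep$ and $\varrho<2w$. Near such a point $V=\cosh(Aw/\ep)I+\sinh(Aw/\ep)Q(t/w)$, so $\p_tV$ has the eigenvalue $(A+o(1))/\ep$. A corresponding eigenvector satisfies $\Hess h(\xi,\xi)=(AH'/2+o(1))|\xi|^2/\ep$.

In each case the left side of \eqref{convex} is at least $|p|^2/(1000\ep)$ for large $j$.
\end{proof}

\section{Frequency doubling and walls on a cylinder}

We now solve $\Delta u+2u=0$, first approximately and then exactly. The passage to an exact solution is algebraic.

\begin{Lem}\label{absorb}
Let $g=g_B+\varphi^2g_F$ be a warped product on $B\times F$ with $\dim F\geq1$. Let $u\in C^\infty(B)$ and $E=\Delta_gu+2u$, and assume that $u^2+|\na u|^2>0$ on the support of $E$. Put
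\[
f=-\frac E{u^2+|\na u|^2},\qquad a=1+fu,\qquad b=1+\frac12\big(fu-\dv_g(f\na u)\big),
\]
with $f=0$ off that support. If $a,b>0$, then $\Delta_{g'}u+2u=0$ for
\[
g'=\frac ba\,g_B+\gamma^2\varphi^2g_F,\qquad\gamma^{\dim F}=b\,(a/b)^{\frac12\dim B}.
\]
\end{Lem}

\begin{proof}
We have
\[
\dv_g(a\na u)=E-2u+f|\na u|^2+u\dv_g(f\na u)=-2bu.
\]
The volume form of $g'$ is $b$ times that of $g$, and the $g'$-gradient of $u$ is $\frac ab\na u$. Hence $\Delta_{g'}u=b^{-1}\dv_g(a\na u)$.
\end{proof}

We keep the notation of Section 3, and put $\tau=2\pi\cdot2^j$ and $\omega(\tau)=\sqrt{\tau^2-2}$. A tame quantity is $O(\tau^\nu)$ for every $\nu>0$.

\begin{Pro}\label{block}
For large $j$ there are a smooth metric $g$ on $Z\times\Theta$ and $u\in C^\infty(Z)$ with $\Delta_gu+2u=0$, such that:
\begin{itemize}
\item[(1)] $\Ric_g\geq-g$, $|g-g_E|\leq\ep$, and $g=g_E$ for $|t|\geq4\ep$;
\item[(2)] $u=e^{\omega(\tau)t}\cos\tau x_1$ for $t\geq4\ep$, and $u=e^{\omega(2\tau)t}\cos2\tau x_1$ for $t\leq-4\ep$;
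\item[(3)] $|u|+|\p u|\leq e^{5\ep\tau}$ for $t\leq4\ep$.
\end{itemize}
\end{Pro}

\begin{proof}
Let $D$ be a large number, to be fixed at the end independently of $j$.

\emph{Step 1: local solutions.} Let $z_0=(t_0,x_0,y_0)$ with $|t_0|\leq3.9\ep$, and let $\delta=\tau^{-1/3}$. We construct real functions $v_0,\dots,v_5$, supported in $\{|z-z_0|\leq\delta\}$, such that
\begin{align}
|\p^\alpha v_i|&\leq C\tau^{|\alpha|}e^{\tau h}\qquad(|\alpha|\leq4),\label{size}\\
|\p^\alpha(\Delta_{g_1}+2)v_i|&\leq\tau^{-D}e^{\tau h}\qquad\ \ (|\alpha|\leq3),\label{error}
\end{align}
and such that the $6\times6$ matrix with rows $e^{-\tau h}(v_i,\p v_i)$ satisfies
\begin{align}
\big|\det\big(e^{-\tau h}(v_i,\p v_i)\big)\big|\geq\tfrac12\quad\text{for }|z-z_0|\leq\tau^{-8}.\label{det}
\end{align}

With $\hbar=1/\tau$, and with $\bar g$ extended complex bilinearly,
\begin{gather*}
(\Delta_{g_1}+2)e^{\tau\Phi}=\tau^2e^{-2\beta}\mathcal E(\Phi)e^{\tau\Phi},\\
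\mathcal E(\Phi)=\la\na\Phi,\na\Phi\ra+\hbar\big(\Delta_{\bar g}\Phi+(n-2)\la\na\beta,\na\Phi\ra\big)+2\hbar^2e^{2\beta}.
\end{gather*}
Take $p,\xi$ at $z_0$ from Proposition \ref{back} and put $\zeta=p+i\xi$, so that $\la\zeta,\zeta\ra=0$. By \eqref{convex} there is a tame $\sigma\geq1$ for which $S=\Hess h-\sigma\bar g$ satisfies $S(p,p)+S(\xi,\xi)=0$ at $z_0$. This identity is the compatibility condition for a real symmetric $S'$ with
\[
S'p=-S\xi,\qquad S'\xi=Sp,
\]
and $S'$ can be taken tame. Then $(S+iS')\zeta=0$. Let $\Phi$ be the quadratic polynomial in $z-z_0$ whose value, gradient and covariant Hessian at $z_0$ are $h(z_0)$, $\zeta$ and $S+iS'$. Then $\la\na\Phi,\na\Phi\ra$ and its differential vanish at $z_0$.

Regard $\hbar$ as a variable of weight two, and give $z-z_0$ weight one. The Taylor series of $\mathcal E(\Phi)$ has no terms of weight less than two. Suppose it has none of weight less than $d\geq2$, and let $P$ be its part of weight $d$. Since $\re\zeta^t=h_t(z_0)$ is bounded away from zero, the constant coefficient problem
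\[
2\p_\zeta\Psi=-P,\qquad\Psi|_{t=t_0}=0
\]
has a polynomial solution of weight $d+1$ with tame coefficients. Adding $\Psi$ to $\Phi$ removes $P$, and all other changes in $\mathcal E$ have weight at least $d+1$. At the stage $d=2$ we also add $\hbar L(z-z_0)$, where $L$ is a bounded complex linear form with $L(\zeta)=0$. We stop when all terms of weight less than $d_0$ have been removed, and call the result $\Phi_L$.

All corrections vanish at $z_0$, and are bounded by a tame multiple of $|z-z_0|^3+\hbar|z-z_0|$. So on $\{|z-z_0|\leq\delta\}$, for large $j$,
\begin{align}
\re\Phi_L\leq h-\tfrac14|z-z_0|^2+\hbar,\qquad|\p\Phi_L|\leq C.\label{gauss}
\end{align}
As $\hbar\leq\delta^2$, the derivatives of $\mathcal E(\Phi_L)$ of order at most three are bounded there by a tame multiple of $\delta^{d_0-3}$.

Let $L_0=0$. For $1\leq i\leq5$ choose $L_i$ with $\re L_i=dz_i$ and $L_i(\zeta)=0$. This only prescribes the imaginary part of $L_i$ on $p$ and $\xi$, so the $L_i$ can be taken bounded. Put
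\[
v_i=\chi(3|z-z_0|/\delta)\re e^{\tau\Phi_{L_i}}.
\]
Then \eqref{size} follows from \eqref{gauss}. By \eqref{gauss} again, terms in which the cutoff is differentiated carry a factor $e^{-\tau^{1/3}/9}$. So \eqref{error} holds if $d_0=d_0(D)$ is large. At $z_0$,
\[
e^{-\tau h}v_i=1,\qquad e^{-\tau h}d(v_i-v_0)=dz_i+o(1)\quad(i\geq1).
\]
Thus the determinant is $1+o(1)$ at $z_0$. Its gradient is $O(\tau^7)$ by \eqref{size}, which gives \eqref{det}.

\emph{Step 2: an approximate solution without singular zeros.} Let $z_0$ range over a $\tau^{-8}$-dense subset of $\{|t|\leq3.9\ep\}$ with $O(\tau^{40})$ elements. For coefficients $c_{z_0,i}\in[-1,1]$ put
\begin{gather*}
u=U+\sum_{z_0,i}c_{z_0,i}v_{z_0,i},\\
U=(1-\chi(t/\ep))e^{\omega(\tau)t}\cos\tau x_1+(1-\chi(-t/\ep))e^{\omega(2\tau)t}\cos2\tau x_1.
\end{gather*}
Then (2) holds, and so does (3), since $h\leq4\ep$. On the slab $\{|t|\leq4\ep\}$ let
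\[
\mathcal N=e^{\tau\min(t,2t)},\qquad\mathcal M=\max(\mathcal N,e^{\tau h}).
\]
For $|\alpha|\leq4$ we have there
\begin{align}
|\p^\alpha U|\leq C\tau^{|\alpha|}\mathcal N,\qquad|\p^\alpha(u-U)|\leq\tau^{41+|\alpha|}e^{\tau h}.\label{parts}
\end{align}
The metric $g_1$ is flat on the support of $U$. So $(\Delta_{g_1}+2)U$ is supported in $\{2\ep\leq|t|\leq3\ep\}$, where $\mathcal N\leq e^{-\ep\tau/4}e^{\tau h}$ by \eqref{H}. Hence $E=(\Delta_{g_1}+2)u$ is supported in the interior of the slab, and
\begin{align}
|\p^\alpha E|\leq\tau^{41-D}\mathcal M\qquad(|\alpha|\leq3).\label{E}
\end{align}
We claim that the coefficients can be chosen so that
\begin{align}
|u|+|\p u|\geq\tau^{-350}\mathcal M\quad\text{on the slab.}\label{lower}
\end{align}

Let $\Sigma$ be the part of the slab where $\mathcal N\leq\tau^{50}e^{\tau h}$. Off $\Sigma$ we have $|t|>3\ep$ by \eqref{H}, so $|U|+|\p U|\geq\mathcal N/2$. There \eqref{lower} follows from \eqref{parts} for any coefficients.

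By \eqref{H}, $\Sigma\subset\{|t|\leq3.8\ep\}$. Choose the coefficients independently and uniformly in $[-1,1]$, and let $G=e^{-\tau h}(u,\p u)\in\R^6$. For $z\in\Sigma$ pick $z_0$ within distance $\tau^{-8}$, and condition on the coefficients of all other centres. By \eqref{det}, the probability that $|G(z)|\leq2\tau^{-300}$ is $O(\tau^{-1800})$. Since $\dim Z=5$, the set $\Sigma$ has a $\tau^{-353}$-dense subset with $O(\tau^{1765})$ elements. So for some choice of coefficients, $|G|>2\tau^{-300}$ on all of this subset. By \eqref{parts}, $|\p G|\leq\tau^{53}$ on the $\tau^{-1}$-neighbourhood of $\Sigma$. Thus $|G|\geq\tau^{-300}$ on $\Sigma$, which proves \eqref{lower}.

\emph{Step 3: correction.} Apply Lemma \ref{absorb} to $g_1$ with $B=Z$ and $F=\Theta$. By \eqref{parts}, \eqref{E} and \eqref{lower}, there is an absolute constant $C_1$ such that, for large $j$,
\[
|\p^\alpha f|\leq\tau^{C_1-D}\mathcal M^{-1}\quad(|\alpha|\leq3),\qquad\|a-1\|_{C^2}+\|b-1\|_{C^2}\leq\tau^{C_1-D}.
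\]
Fix $D=C_1+1$. The resulting metric $g$ agrees with $g_1$ off the slab, and $\|g-g_1\|_{C^2}\leq\tau^{-1/2}$. The $C^2$ norm of $g_1$ is tame, so $\Ric_g-\Ric_{g_1}=o(1)$. Now (1) follows from Proposition \ref{back}.
\end{proof}

Stacking these slabs gives a wall. We write $\ep_j,\tau_j$ to show the dependence on $j$. Let $S^1_r$ be the circle of radius $r$, with angle $\vartheta$.

\begin{Pro}\label{wall}
For every large $J$, put $r=1/(2\tau_J)$, and let $g_E$ be the flat metric on $\R\times S^1_r\times\T^{n-2}$. There are $l_J>0$ with $l_J\to0$, a continuous metric $g$ on this cylinder, and a $C^1$ weak solution of $\Delta_gu+2u=0$, such that:
\begin{itemize}
\item[(1)] $\frac12g_E\leq g\leq2g_E$, and $g$ is a uniform limit of smooth metrics with $\Ric\geq-1$ which equal $g_E$ for $t\notin[0,l_J]$;
\item[(2)] $u=0$ for $t\leq0$, and $u$ is a positive multiple of $e^{t\sqrt{r^{-2}-2}}\cos\vartheta$ for $t\geq l_J$.
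\end{itemize}
\end{Pro}

\begin{proof}
Take $\Theta=S^1_r\times\T^{n-6}$ and $t_j=9\sum_{i\geq j}\ep_i$. The slabs $\{|t-t_j|\leq4\ep_j\}$, $j\geq J$, are disjoint and accumulate at $t=0$. On the $j$-th slab let $g$ be the translate of the metric of Proposition \ref{block}, and let $g=g_E$ elsewhere. Keeping only finitely many slabs gives the smooth approximations.

Let $u_j$ be the solution of Proposition \ref{block}, translated by $t_j$. Put $c_J=1$ and $c_{j+1}=c_j\exp(-9\ep_j\omega(\tau_{j+1}))$. Then $c_ju_j=c_{j+1}u_{j+1}$ between the two slabs, so these functions define a smooth solution $u$ on $\{t>0\}$. For $j>J$ we have $c_j\leq e^{-8\ep_j\tau_j}$, and therefore
\[
|u|+|\p u|\leq e^{-3\ep_j\tau_j}\quad\text{for }t_{j+1}+4\ep_{j+1}\leq t\leq t_j+4\ep_j.
\]
So the extension of $u$ by zero is $C^1$. Integrating by parts on $\{t>t'\}$ and letting $t'\to0$ shows that it is a weak solution.

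It remains to change the mode at the upper end. Write $\ep=\ep_J$, $\tau=\tau_J$ and $\hat t=t-t_J-8\ep$. After multiplication by a positive constant, $u=e^{\omega(\tau)\hat t}\cos\tau x_1$ for $\hat t\geq-4\ep$. On that set replace $u$ by
\[
\chi(\hat t/\ep)e^{\omega(\tau)\hat t}\cos\tau x_1+\chi(-\hat t/\ep)e^{\omega(2\tau)\hat t}\cos\vartheta.
\]
Without the cutoffs both terms solve the flat equation, so the error is supported in $\{2\ep\leq|\hat t|\leq3\ep\}$. There the amplitude of the term being cut off is at most $e^{-\ep\tau}$ times the amplitude of the other, and $|u|+|\na u|$ is at least half of the larger amplitude. Each derivative costs a factor $O(\tau)$. We apply Lemma \ref{absorb} on $\{\hat t>-4\ep\}$, now with the $y$-torus as the fibre. This changes the metric only in $\{|\hat t|\leq3\ep\}$, by $O(\tau^Ce^{-\ep\tau})$ in $C^2$. The proposition follows with $l_J=t_J+12\ep_J$.
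\end{proof}

\section{Failure of Courant's theorem on Ricci limit spaces}

We are ready to prove Theorem \ref{main}. Put $m=k-1$, and let $g_F$ be the flat metric of $F=\T^{n-2}$. On the unit sphere minus its poles we use the isothermal coordinates
\[
g_{S^2}=\frac{ds^2+d\vartheta^2}{\cosh^2s},\qquad X_1=\frac{\cos\vartheta}{\cosh s},
\]
where $X_1,X_2,X_3$ are the coordinate functions of $\R^3$. The eigenvalue $2$ of the sphere is triple, and we first make it simple.

\begin{Lem}\label{bead}
There is a smooth metric $g_0$ on $S^2\times F$, equal to the product metric outside $\{|s|<1\}$, for which $\Delta X_1+2X_1=0$ and $\lambda_2=2<\lambda_3$.
\end{Lem}

\begin{proof}
Let $W$ be the rotation field about the $X_1$-axis, multiplied by a non-zero cutoff supported in $\{|s|<1\}$, with $|W|\leq1$. Define $g_0$ by
\[
g_0^{-1}=g_{S^2}^{-1}+W\otimes W+(1+|W|^2)^{-\frac1{n-2}}g_F^{-1}.
\]
It has the same volume form as the product metric. As $WX_1=0$, the function $X_1$ is still an eigenfunction with eigenvalue $2$. Furthermore
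\[
\int|\na v|_{g_0}^2\geq\int\big(|\na_{S^2}v|^2+\tfrac12|\na_Fv|^2\big)+\int(Wv)^2.
\]
The first form on the right has the eigenvalues $0,2,2,2$, with eigenfunctions $1,X_1,X_2,X_3$, and all its other eigenvalues are at least $6$. So if $v\perp1,X_1$ and $\int|\na v|_{g_0}^2\leq2\int v^2$, then $v\in\operatorname{span}\{X_2,X_3\}$ and $Wv=0$. This forces $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the space.} Let $J$ be large, and let $r,l_J$ be as in Proposition \ref{wall}. We open the two poles into flat necks of radius $r$. Define $s_0=O(\log(1/r))$ by $\tanh(s_0+1)=\sqrt{1-2r^2}$. Let $\kappa$ be the odd function given for $s\geq0$ by
\[
\kappa(s)=\chi(s-s_0+2)\tanh s+\big(1-\chi(s-s_0+2)\big)\sqrt{1-2r^2}.
\]
It is non-decreasing, and $\kappa'+1-\kappa^2=O(r^2)$ for $|s|\geq s_0$. Put
\[
\rho=\tfrac12(1-\kappa^2+\kappa')>0,\qquad\psi(s)=\exp\Big(-\int_0^s\kappa\Big).
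\]
Then $-\psi''+\psi=2\rho\psi$. Thus $\psi(s)\cos\vartheta$ solves $\Delta u+2u=0$ for the metric
\begin{align}
\rho(s)(ds^2+d\vartheta^2)+g_F.\label{neck}
\end{align}
On $\{|s|\leq s_0\}$ this metric is $g_{S^2}+g_F$ and the solution is $X_1$. We replace the metric there by $g_0$, which preserves the solution. On $\{|s|\geq s_0+1\}$ we have $\rho=r^2$, and $\psi$ is a multiple of $e^{-|s|\sqrt{1-2r^2}}$.

Let $s_1=s_0+1+2l_J/r$. On each of the two necks $\{s_0+1\leq|s|\leq s_1\}$, use the coordinate
\[
t=r(s_1-|s|)-l_J/2\in[-l_J/2,\,3l_J/2].
\]
In this coordinate the metric is $g_E$, and the solution is a positive multiple of $e^{t\sqrt{r^{-2}-2}}\cos\vartheta$. We replace them by the metric and the matching multiple of the solution in Proposition \ref{wall}. This gives a bead $\{|s|\leq s_1\}$ which is flat near its boundary, and a non-zero solution on it which vanishes near the boundary.

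Glue $m$ beads cyclically. We obtain an $n$-torus $X_J$ with a continuous metric $g$. For fixed $J$, it is a uniform limit of smooth metrics with a common lower Ricci bound. The identity maps from these manifolds to $X_J$ have bi-Lipschitz constants tending to $1$. Hence $X_J$ is a non-collapsed Ricci limit space, $\mathcal H^n$ is the volume measure of $g$, and the Dirichlet form of $X_J$ is $\int|\na v|_g^2$. The solutions on the beads, extended by zero, are eigenfunctions $u_1,\dots,u_m$ of $X_J$ with eigenvalue $2$ and disjoint supports.

\emph{Step 2: the position of the eigenvalue.} We claim that
\begin{align}
\lambda_{2m+1}(X_J)>2\quad\text{for large }J.\label{gap}
\end{align}
First we show that functions of bounded energy do not concentrate in the necks. On a line parallel to the $s$-axis in a bead, for $1\leq s\leq s_1$,
\[
v(s)^2\leq2\int_0^1v^2+2s\int_0^{s_1}(\p_sv)^2,
\]
and similarly for negative $s$. The metric $g$ is comparable with \eqref{neck}, with constants independent of $J$. Multiplying by $\rho$ and integrating, we get for $T\geq1$
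\begin{align}
\int_{\{|s|\geq T\}}v^2\leq C\Big(\int_T^{s_1}s\rho\,ds\Big)\int_{X_J}\big(v^2+|\na v|^2\big).\label{tail}
\end{align}
Here
\begin{align}
\int_T^{s_1}s\rho\,ds\leq\int_T^\infty\frac{s\,ds}{\cosh^2s}+Cr^2s_1^2,\qquad rs_1\to0\ \text{ as }J\to\infty.\label{tail2}
\end{align}

Suppose that \eqref{gap} fails along a sequence $J\to\infty$. Then there are $v_J$ with $\int v_J^2=1$ and $\int|\na v_J|^2\leq2$ which satisfy $2m$ linear conditions of our choice. We require that $v_J$ be orthogonal to $1$ and to $X_1$ on the part $\{|s|\leq s_0\}$ of each bead. These parts exhaust $m$ copies of $(S^2\times F,g_0)$ with the fibres over the poles removed.

A subsequence converges to some $v$, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$, and $\int|\na v|^2\leq2$. By \eqref{tail} and \eqref{tail2}, $\int v^2=1$ and $v\perp1,X_1$ on each copy. The removed fibres have codimension two, so $v\in W^{1,2}(S^2\times F)$ on each copy. Lemma \ref{bead} now gives $\int|\na v|^2>2$. This contradiction proves \eqref{gap}.

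\emph{Step 3: the count.} Fix $J$ as in \eqref{gap}, and let $k_0$ be the least index with $\lambda_{k_0}(X_J)=2$. The multiplicity is at least $m$, so $k_0+m-1\leq2m$, that is, $k_0\leq m+1$. Each $u_i$ has mean zero and so takes both signs. As the supports are disjoint, $u=u_1+\dots+u_m$ has at least $2m$ nodal domains. By Theorem \ref{upper} it has at most $2k_0-2\leq2m$. Therefore $k_0=m+1=k$, and $u$ has exactly $2k-2$ nodal domains.

Finally, multiplying the metrics by a large constant makes the Ricci curvature of the approximating manifolds at least $K$. This changes neither the index of the eigenvalue nor the nodal domains.
\end{proof}

\begin{Rem}
In these examples $\lambda_{k-1}<\lambda_k=\dots=\lambda_{2k-2}<\lambda_{2k-1}$, so the bound $k+\mu-1$ is attained as well. They also show that the finitely many exceptions allowed by \cite{DFV} do occur, and that the largest exceptional index has no bound in terms of $K$ and $n$ alone.
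\end{Rem}

\begin{Rem}
An $\RCD(K,6)$ space is $\RCD(K,N)$ for all $N\geq6$, so Theorem \ref{upper} is sharp whenever $K<0$ and $N\geq6$. The construction uses five variables in $Z$ and one fibre direction in Lemma \ref{absorb}, and opening the necks creates negative curvature. It makes no assertion about $N<6$ or $K\geq0$.
\end{Rem}

\end{document}
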